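\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{\textbf{Remark}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\empha}[1]{\textbf{\emph{#1}}}

\begin{document}
\title{\textbf{Quadratic Forms and Brauer Classes over Arithmetic Surfaces Henselian along a Curve}}
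\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a 2-dimensional excellent domain of characteristic 0 which is henselian along a nonzero ideal $I$, with $R/I$ finitely generated over $\Z$. The basic example is $\Z[\![t]\!]$. We prove that the fraction field $K$ of $R$ has $u$-invariant 8, that the index of every Brauer class over $K$ divides the square of its period, and that every sum of squares in $K$ is a sum of five squares. No prime is assumed to be invertible in $R$. The main step is a local-global principle for homogeneous spaces of rational groups over 2-dimensional henselian pairs. The wild primes are handled by a second patching argument, which cuts the $p$-adic open unit disc into a closed disc and a boundary annulus.
\end{abstract}

\section{Introduction}\label{sec1}

Two theorems govern quadratic forms and division algebras over the function field of a curve over a $p$-adic field. The first says that the index of a Brauer class divides the square of its period. It is due to Saltman (\cite{Salt97}) for periods prime to $p$ and to Parimala--Suresh (\cite{PS14}) in general. The second says that quadratic forms of rank 9 are isotropic. It is due to Parimala--Suresh (\cite{PS10}) for $p\neq 2$, with another proof by Harbater--Hartmann--Krashen (\cite{HHK09}), and to Leep (\cite{Le13}), building on Heath-Brown (\cite{HB10}), for all $p$.

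Analogous statements have been studied for the fraction field of a 2-dimensional henselian \emph{local} domain, starting with the work of Colliot-Th\'el\`ene--Ojanguren--Parimala (\cite{CTOP}). When the residue field is finite, both statements were proved by Hu (\cite{Hu13}), away from the residue characteristic; see also \cite{HHK09} and \cite{HHK15} for power series rings over a complete discrete valuation ring.

These fields describe an arithmetic surface near a closed fiber or near a closed point, so they see only one prime number. In this paper we consider neighborhoods of curves which may be horizontal, such as the curve $t=0$ in $\Spec\Z[t]$. Such a neighborhood can have closed points of every characteristic, and number fields occur among its residue fields.

Let us call $R$ an \emph{arithmetic henselian domain} if it is a 2-dimensional excellent domain of characteristic 0, and if it has an ideal $I\neq 0$ such that the pair $(R,I)$ is henselian and $R/I$ is a finitely generated $\Z$-algebra. Typical examples are the ring $\mathcal{O}[\![t]\!]$, where $\mathcal{O}$ is a ring of $S$-integers in a number field, and the henselization of an affine arithmetic surface along any nonempty proper closed subset. The class also contains the 2-dimensional excellent henselian local domains of characteristic 0 with finite residue field, and it is stable under finite extensions of domains. We do not assume that $R$ is regular.

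\

Our main results are the following two theorems.

\begin{thm}\label{thmU}
Let $K$ be the fraction field of an arithmetic henselian domain.

Then $u(K)=8$. In particular, if $\mathcal{O}$ is the ring of integers of a totally imaginary number field, then every quadratic form in at least $9$ variables over $\mathcal{O}[\![t]\!]$ has a nontrivial zero.
\end{thm}

Here $u(K)$ is the supremum of the ranks of the anisotropic forms over $K$ whose Witt class is torsion. If $K$ is not formally real, then every Witt class is torsion and this is the usual $u$-invariant.

\begin{thm}\label{thmPI}
Let $K$ be the fraction field of an arithmetic henselian domain.

Then $\ind(\alpha)$ divides $\per(\alpha)^2$ for every $\alpha\in\Br(K)$.
\end{thm}

Over $\Frac(\Z[\![t]\!])$ the bound is attained for every period (Example$\;$\ref{examSharp}). We have not found either theorem in the literature when $\Spec(R/I)$ dominates $\Spec\Z$, even for $R=\Z[\![t]\!]$ or $\Z[i][\![t]\!]$. For these two rings the results away from the residue characteristic are not sufficient at any prime, since no prime is invertible.

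The henselian hypothesis is essential to our method. We neither prove nor use the corresponding statements for function fields of curves over number fields, about which the reader may consult \cite{LPS14} and \cite{Su20}.

\

As a byproduct, we show that every sum of squares in $K$ is a sum of five squares (Thm.$\;$\ref{thmP}). Sums of squares in the ring $\Z[\![t]\!]$ itself were considered in \cite{CDLR}, and the bound five for fields of transcendence degree one over $\Q$ is a theorem of Benoist (\cite{Be25}).

\

All of these results rest on a local-global principle which requires no arithmetic hypothesis.

\begin{thm}\label{thmLG}
Let $R$ be a $2$-dimensional excellent normal domain of characteristic $0$ with fraction field $K$, and let $t\in R$ be a nonzero element such that $(R,tR)$ is henselian. Let $G$ be a connected linear algebraic group over $K$ which is a $K$-rational variety. Let $X$ be an affine $K$-variety with an action of $G$, such that $G(E)$ is transitive on $X(E)$ for every field extension $E/K$.

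If $X$ has a point over $\Frac(\widehat{R}_{\p})$ for every prime ideal $\p$ containing $t$, then $X$ has a point over $K$.
\end{thm}

For function fields of curves over complete discretely valued fields, such a statement is due to Harbater--Hartmann--Krashen (\cite{HHK09}), and our factorization lemma (Prop.$\;$\ref{propFact}) adapts their successive approximation. Patching over $\Z[\![t]\!]$ was used by Harbater to construct Galois covers (\cite{Ha88}).

Theorem$\;$\ref{thmLG} reduces our problems to complete discretely valued fields and to finite extensions of $\Frac(\Z_p[\![t]\!])$. In the latter case the difficulty lies at the prime $p$. A unit of $\Z_p[\![t]\!]$ need not be a polynomial times a $p$-th power, so Weierstrass preparation alone does not lead back to $\Q_p(t)$. We therefore patch a second time, between an annulus near the boundary of the open unit disc and the complementary closed disc. Over the annulus, points are supplied by the completion at $(p)$. Over the closed disc, quadratic forms and algebras do come from $p$-adic curves. The idea of patching over a blow-up of a local ring comes from \cite{HHK15}, and patching on Berkovich curves was developed by Mehmeti (\cite{Me19}).

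\

The paper is organized as follows. Section \ref{sec2} collects the approximation theorems and the facts on valued fields that we need. In section \ref{sec3} we prove the factorization lemma and apply it twice, first to a henselian pair and then to $\Z_p[\![t]\!]$. Theorems \ref{thmU} and \ref{thmPI} are proved in section \ref{sec4}.

\

The following conventions are in force throughout.

\

$\bullet$ Rings are commutative with 1, except for Azumaya algebras. ``Complete'' includes ``separated''.

$\bullet$ Quadratic forms in characteristic 0 are assumed to be nonsingular. This is harmless, since a singular form over a field has a nontrivial zero.

$\bullet$ If $R$ is an excellent normal domain with fraction field $K$ and $\p$ is a prime ideal, the completed local ring $\widehat{R}_{\p}$ is a normal domain, and $K_{\p}$ denotes its fraction field.

$\bullet$ A \emph{$p$-adic function field} is a finite extension of $\Q_p(t)$.

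$\bullet$ An action on the empty set is considered to be transitive.

\section{Some preliminaries}\label{sec2}

\subsection{Approximation over henselian pairs}

We will use two approximation theorems.

\begin{thm}\label{thmApprox}
Let $(A,J)$ be a henselian pair with $A$ noetherian, and let $\widehat{A}$ be the $J$-adic completion of $A$.

$(\mathrm{i})$ $($Artin, Popescu$)$ If $A$ is excellent, then every solution in $\widehat{A}$ of a finite system of polynomial equations over $A$ is a $J$-adic limit of solutions in $A$.

$(\mathrm{ii})$ $($Elkik, Gabber--Ramero$)$ Suppose that $J=sA$ for a nonzerodivisor $s$ such that $A[1/s]$ is a $\Q$-algebra. Let $H$ be a linear algebraic group over $\Q$ with reductive identity component. Then the map
\[
H^1_{\text{\'et}}(A[1/s],\,H)\lra H^1_{\text{\'et}}(\widehat{A}[1/s],\,H)
\]
is bijective.
\end{thm}
\begin{proof}
(i) \cite[Tag 0AH5]{SP}. (ii) \cite[Thm.$\;$5.8.14]{GR03}; see also \cite[$\S$2]{BC22}.
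\end{proof}

\begin{coro}\label{coroEC}
In the situation of Thm.$\;\ref{thmApprox}$ $(\mathrm{i})$, suppose that $A$ and $\widehat{A}$ are domains. If a scheme of finite type over $\Frac(A)$ has a point over $\Frac(\widehat{A})$, then it has a point over $\Frac(A)$.
\end{coro}
\begin{proof}
We may assume the scheme is affine. Write the point as $(a_1/b,\dotsc,a_n/b)$ with $a_i,b\in\widehat{A}$. Homogenize the equations, clear their denominators and approximate $(a_1,\dotsc,a_n,b)$. A close enough approximation of $b$ is nonzero.
\end{proof}

\subsection{Two homogeneous varieties}\label{secHom}

\begin{defn}
An affine variety $X$ over a field $K$ of characteristic 0 is \empha{rationally homogeneous} if it has an action of a connected $K$-rational linear algebraic group $G$, such that $G(E)$ is transitive on $X(E)$ for every field extension $E/K$.
\end{defn}

Let $C$ be a $\Q$-algebra and $L$ a finite \'etale $C$-algebra of degree $n$. We attach affine $C$-schemes to quadratic spaces and to Azumaya algebras over $L$, compatibly with base change in $C$.

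For a quadratic space $\phi$ of rank $N\ge 3$ over $L$, with polar form $b_{\phi}$, let $X(L,\phi)$ be the Weil restriction to $C$ of the $L$-scheme
\[
\{\,(x,y)\;|\;\phi(x)=\phi(y)=0,\;\; b_{\phi}(x,y)=1\,\}.
\]
For an Azumaya algebra $D$ of degree $N$ over $L$ and an integer $1\le r\le N$, let $X(L,D,r)$ be the Weil restriction to $C$ of the $L$-scheme
\[
\{\,\varepsilon\in D\;|\;\varepsilon^2=\varepsilon,\;\;\mathrm{Trd}(\varepsilon)=r\,\}.
\]

\begin{lemma}\label{lemmaHom}
Suppose that $C$ and $L$ are fields. Then $X(L,\phi)$ and $X(L,D,r)$ are rationally homogeneous. The first has a $C$-point if and only if $\phi$ is isotropic. The second has a $C$-point if and only if $\ind(D)$ divides $r$.
\end{lemma}
\begin{proof}
Weil restriction along $L/C$ preserves connected rational groups, and $L\otimes_CE$ is a product of fields for every field $E/C$. So we may assume $L=C$.

An isotropic vector can be completed to a hyperbolic pair. By Witt's theorem, any two hyperbolic pairs differ by an isometry. Since $N\ge 3$, its determinant can be corrected by a reflection which fixes one of the pairs. The group $\mathrm{SO}(\phi)$ is rational by the Cayley transform.

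The right ideal $\varepsilon D$ has reduced dimension $\mathrm{Trd}(\varepsilon)$, and the reduced dimensions of right ideals are the multiples of $\ind(D)$ up to $N$. If $\varepsilon$ and $\varepsilon'$ have the same reduced trace, then $\varepsilon D\cong\varepsilon'D$ and $(1-\varepsilon)D\cong(1-\varepsilon')D$. Hence they are conjugate under the rational group $\mathrm{GL}_1(D)$.
\end{proof}

Pairs $(L,\phi)$ and $(L,D)$ with given $n$ and $N$ are \'etale locally isomorphic to the split ones. They are therefore classified by torsors under $\mathrm{O}_N^{\,n}\rtimes S_n$ and $\mathrm{PGL}_N^{\,n}\rtimes S_n$ respectively, and Thm.$\;$\ref{thmApprox} (ii) applies to their isomorphism classes.

\subsection{$p$-adic function fields and valued fields}

Apart from classical facts on local and global fields, our arithmetic input is the following.

\begin{thm}[\cite{Salt97}, \cite{PS10}, \cite{Le13}, \cite{PS14}]\label{thmKnown}
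Let $p$ be any prime number.

$(\mathrm{i})$ Every quadratic form of rank $\ge 9$ over a $p$-adic function field is isotropic.

$(\mathrm{ii})$ Every Brauer class $\alpha$ over a $p$-adic function field satisfies $\ind(\alpha)\,|\,\per(\alpha)^2$.

$(\mathrm{iii})$ Let $E$ be a complete discretely valued field of characteristic $0$ whose residue field $\kappa$ has characteristic $p$ and satisfies $[\kappa:\kappa^p]=p$. Then every $\alpha\in\Br(E)$ of $p$-power period satisfies $\ind(\alpha)\,|\,\per(\alpha)^2$.
\end{thm}

Part (iii) is the case $n=1$ of the bound $2n$ obtained in \cite{PS14} for the Brauer $p$-dimension when $[\kappa:\kappa^p]=p^n$.

\begin{defn}
A field $\kappa$ is \empha{of local or global type} if it is a global field, or the fraction field of an excellent henselian discrete valuation ring with finite residue field.
\end{defn}

Such a field has the following properties.

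(a) If $\kappa$ is not formally real, every homogeneous quadratic polynomial in 5 variables over $\kappa$ has a nontrivial zero.

(b) Period and index coincide in $\Br(\kappa)$.

(c) If $\kappa$ has characteristic $p>0$, then $[\kappa:\kappa^p]=p$.

\noindent These are classical for global and local fields. In the henselian case, (a) and (b) descend from the completion by Coro.$\;$\ref{coroEC}, and (c) holds because $\kappa$ is imperfect and its completion is separable over it.

\begin{prop}\label{propDVF}
Let $E$ be a complete discretely valued field of characteristic $0$ whose residue field $\kappa$ is of local or global type.

$(\mathrm{i})$ Every torsion quadratic form of rank $\ge 9$ over $E$ is isotropic.

$(\mathrm{ii})$ Every $\alpha\in\Br(E)$ satisfies $\ind(\alpha)\,|\,\per(\alpha)^2$.

$(\mathrm{iii})$ Every sum of squares in $E$ is a sum of five squares.
\end{prop}
\begin{proof}
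Let $v$ be the valuation and $\pi$ a uniformizer.

(i) Suppose first that $\kappa$ is not formally real. We recall Springer's argument (\cite{Sp55}), which is valid in residue characteristic 2. Let $\phi$ be anisotropic. For linearly independent vectors $x,y$, the polynomial $\phi(x+Ty)$ is irreducible, so its Newton polygon gives
\[
2v(b_{\phi}(x,y))\ge v(\phi(x))+v(\phi(y)).
\]
This inequality is also true for dependent vectors. Hence $\Lambda_j=\{x\,|\,v(\phi(x))\ge j\}$ is a module over the valuation ring. The module $\Lambda_0$ contains a lattice and lies in the dual of that lattice, so it is a lattice. We have $\Lambda_2=\pi\Lambda_0$, and $\pi^{-j}\phi$ induces a quadratic polynomial without nontrivial zeros on the $\kappa$-vector space $\Lambda_j/\Lambda_{j+1}$. By (a), the rank of $\phi$ is at most $4+4$.

If $\kappa$ is formally real, it is a number field. Both residue forms of a torsion form are torsion, so they have signature 0 at all real places. One of them has rank $\ge 5$, and we conclude by the Hasse--Minkowski theorem and Hensel's lemma.

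(ii) We may assume that $e=\per(\alpha)$ is a prime power. By (c) and Thm.$\;$\ref{thmKnown} (iii), we may also assume that $e$ is invertible in $\kappa$. Then $\alpha=\alpha_0+(\chi,\pi)$, where $\alpha_0$ is the unramified lift of a class in $\Br(\kappa)$ killed by $e$ and $\chi$ is an unramified character killed by $e$. By (b), both summands have index dividing $e$.

(iii) If $\kappa$ is not formally real, then $\langle 1,1,1,1,1\rangle$ is isotropic over $E$, hence universal. Indeed, either $\kappa$ has characteristic 0 and we use (a) and Hensel's lemma, or $E$ contains some $\Q_p$. If $\kappa$ is a real number field, a nonzero sum of squares in $E$ has the form $\pi^{2j}c$, where $c$ is a unit with totally positive residue. This residue is a sum of four squares, and so is $c$.
\end{proof}

\section{Patching over two-dimensional henselian pairs}\label{sec3}

In this section we prove a factorization result for rational groups. We deduce from it Theorem$\;$\ref{thmLG} and a complementary statement over $\Z_p[\![t]\!]$.

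\subsection{Factorization in rational groups}

Let $R$ be a domain of characteristic 0 with fraction field $K$, and let $0\neq t\in R$.

\begin{defn}\label{defnDatum}
A \empha{patching datum} for $(R,t)$ is a diagram of $R$-algebras $R_1\to R_0\leftarrow R_2$ with the following properties, where $K_i:=R_i\otimes_RK$.

(P.1) The rings $R_1$ and $R_2$ are $t$-adically complete. The ring $R_0$ is a finite product of complete discrete valuation rings, each of which contains $R$ and has $t$ in its maximal ideal.

(P.2) The sequence $0\to R\to R_1\oplus R_2\to R_0\to 0$, in which the second map is the difference, is exact.

(P.3) The ring $K_2$ is a finite product of fields, and $K_2\to K_0$ is injective with dense image.
\end{defn}

By (P.1), $K_0=R_0[1/t]$ is a finite product of complete valued fields. Density in (P.3) refers to its product topology.

\begin{prop}[{cf. \cite[$\S$3]{HHK09}}]\label{propFact}
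Fix a patching datum for $(R,t)$.

$(\mathrm{i})$ If $G$ is a connected $K$-rational linear algebraic group, then $G(K_0)=G(K_1)\,G(K_2)$.

$(\mathrm{ii})$ If a rationally homogeneous $K$-variety $X$ has points over $K_1$ and over $K_2$, then it has a point over $K$.
\end{prop}
\begin{proof}
(i) After a translation, we can identify an open neighborhood $U$ of $1$ in $G$ with an open neighborhood of $0$ in $\mathbb{A}^m_K$, with $1$ corresponding to $0$. Near the origin the multiplication is given by
\[
\mu(x,y)=x+y+\frac{P(x,y)}{Q(x,y)}\,,
\]
where $P\in R[x,y]^m$ has no terms of degree $<2$, and $Q\in R[x,y]$ has constant term $\delta\neq 0$. Multiplying $P$ and $Q$ by a suitable polynomial, we may assume that the open set $Q\neq 0$ lies in $U\times U$ and is mapped into $U$ by the multiplication. Now divide the coordinates by $\delta$. This replaces $P$ by $\delta^{-2}P(\delta x,\delta y)$ and $Q$ by $\delta^{-1}Q(\delta x,\delta y)$, which still have coefficients in $R$. So we may assume $Q(0,0)=1$.

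Then $Q$ takes unit values on $(tR_i)^{2m}$ for $i=0,1,2$. Thus every element of $(tR_i)^m$ defines a point of $U(K_i)$, and the product of two such points is given by $\mu$. Moreover, $\rho=P/Q$ is a vector of power series over $R$ without terms of degree $<2$. Consequently, if $x,y\in(tR_0)^m$ are changed by multiples of $t^j$, where $j\ge 1$, then $\rho(x,y)$ changes by a multiple of $t^{j+1}$.

We claim that the open neighborhood $\Omega=(tR_0)^m$ of $1$ in $G(K_0)$ lies in $G(K_1)G(K_2)$. Let $z\in\Omega$ and put $x_1=y_1=0$. Suppose we have $x_j\in(tR_1)^m$ and $y_j\in(tR_2)^m$ with $z-\mu(x_j,y_j)=t^jc$ for some $c\in R_0^m$. By (P.2), $c=c_1+c_2$ with $c_i\in R_i^m$. Put
\[
x_{j+1}=x_j+t^jc_1\,,\qquad y_{j+1}=y_j+t^jc_2\,.
\]
Then $z-\mu(x_{j+1},y_{j+1})\in(t^{j+1}R_0)^m$. By (P.1) the two sequences converge, and their limits satisfy $\mu(x,y)=z$. This proves the claim.

Now let $g\in G(K_0)$ be arbitrary. Since $G$ is smooth and connected, $U(K_0)$ is dense in $G(K_0)$. So $\Omega^{-1}g\cap U(K_0)$ is a nonempty open subset of $K_0^m$, and by (P.3) it contains an element $h\in K_2^m$. Each field factor of $K_2$ embeds in a factor of $K_0$, whence $h\in U(K_2)$. Therefore $g\in\Omega h\subseteq G(K_1)G(K_2)$.

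(ii) Let $\xi_i\in X(K_i)$ for $i=1,2$. As $K_0$ is a finite product of fields, $\xi_1=g\xi_2$ in $X(K_0)$ for some $g\in G(K_0)$. Write $g=g_1g_2$ as in (i). Then $g_1^{-1}\xi_1$ and $g_2\xi_2$ have the same image in $X(K_0)$. Tensoring (P.2) with $K$ gives $K=K_1\times_{K_0}K_2$. Since $X$ is affine, these two points come from a point of $X(K)$.
\end{proof}

Condition (P.3) will be checked with the next lemma.

\begin{lemma}\label{lemmaField}
Let $R$ be a $2$-dimensional noetherian domain with fraction field $K$, which is $t$-adically complete for some $t\neq 0$. Let $S\supseteq R$ be a $2$-dimensional noetherian local domain whose maximal ideal contains $t$ and whose residue field is a quotient of $R$.

Then $S\otimes_RK=\Frac(S)$.
\end{lemma}
\begin{proof}
It suffices to show that $\q\cap R\neq 0$ for every nonzero prime $\q$ of $S$. This is clear if $t\in\q$. Otherwise $S/\q$ has dimension 1, and $S/(\q+tS)$ has finite length, so it is a finite $R$-module. As $R$ is $t$-adically complete and $S/\q$ is $t$-adically separated, $S/\q$ is a finite $R$-module. Comparing dimensions, we see that $R\to S/\q$ is not injective.
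\end{proof}

\subsection{The local-global principle}

\begin{proof}[Proof of Thm.$\;\ref{thmLG}$]
Let $R'$ be the $t$-adic completion of $R$. It is normal, because $R\to R'$ is a regular homomorphism. The ring $R/tR$ has no nontrivial idempotents, since they would lift to $R$. Hence $R'$ is a domain. The rings $R$ and $R'$ have the same completed local rings at the primes containing $t$, and these include all maximal ideals. In particular $\dim R'=2$. By Coro.$\;$\ref{coroEC} it suffices to find a point over $\Frac(R')$. So from now on we assume that $R$ is $t$-adically complete. Of its excellence, we only retain the fact that the rings $\widehat{R}_{\p}$ with $t\in\p$ are normal domains.

Let $\eta_1,\dotsc,\eta_n$ be the minimal primes of $tR$. Each $R_{\eta_j}$ is a discrete valuation ring of characteristic 0, so its henselization is excellent. By Coro.$\;$\ref{coroEC}, $X$ has a point over the fraction field of this henselization. Hence there is an \'etale $R$-algebra $B_j$, with an $R$-homomorphism $B_j\to\Frac(R/\eta_j)$, such that $X(B_j\otimes_RK)\neq\emptyset$. Choose $f\in R$ outside $\eta_1\cup\dots\cup\eta_n$ such that the $\eta_j$ become pairwise comaximal in $R[1/f]$ and each $B_j$ maps into $(R/\eta_j)[1/f]$.

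Let $R_1$ be the $t$-adic completion of $R[1/f]$. Since $\prod B_j$ is \'etale over $R$, the homomorphism
\[
\prod_jB_j\lra\prod_j(R/\eta_j)[1/f]=(R_1/tR_1)_{\mathrm{red}}
\]
lifts to $R_1$. Therefore $X(R_1\otimes_RK)\neq\emptyset$. If $f$ is a unit, then $R_1=R$ and we are done.

Otherwise, the set $\mathcal{P}$ of primes containing both $t$ and $f$ is nonempty. Its members have height 2, so they are maximal and finite in number. Put $R_2=\prod_{\p\in\mathcal{P}}\widehat{R}_{\p}$, and let $R_0$ be the $t$-adic completion of $R_2[1/f]$. We check that $R_1\to R_0\leftarrow R_2$ is a patching datum.

For $\p\in\mathcal{P}$, the ideal $(t,f)\widehat{R}_{\p}$ is primary to the maximal ideal. So the primes of $\widehat{R}_{\p}[1/f]$ containing $t$ form a finite nonempty set of height 1 primes. By normality, the $t$-adic completion of this ring is a nonzero finite product of complete discrete valuation rings, each containing $\widehat{R}_{\p}$. This gives (P.1). By Lemma$\;$\ref{lemmaField} we have $K_2=\prod_{\p\in\mathcal{P}}K_{\p}$. This ring injects into $K_0$ and contains the dense subring $R_2[1/ft]$, which gives (P.3).

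Finally, let $A=R/t^jR$ with $j\ge 1$. As $R$ is normal, $A$ has no embedded primes, so $f$ is a nonzerodivisor in $A$. The $f$-adic completion $\widehat{A}$ of $A$ is $R_2/t^jR_2$, and $A[1/f]/A\cong\widehat{A}[1/f]/\widehat{A}$. Thus the sequence
\[
0\lra A\lra A[1/f]\oplus\widehat{A}\lra\widehat{A}[1/f]\lra 0
\]
is exact. The transition maps in $j$ are surjective, so the inverse limit is exact as well. This is (P.2).

By hypothesis $X(K_2)\neq\emptyset$, and Prop.$\;$\ref{propFact} (ii) completes the proof.
\end{proof}

\begin{coro}\label{coroLG}
Let $R$, $t$ and $K$ be as in Thm.$\;\ref{thmLG}$, and let $\p$ run over the primes containing $t$.

$(\mathrm{i})$ A quadratic form of rank $\ge 3$ over $K$ is isotropic if it is isotropic over every $K_{\p}$.

$(\mathrm{ii})$ The index of $\alpha\in\Br(K)$ is the least common multiple of its indices over the $K_{\p}$.
\end{coro}
\begin{proof}
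Use Lemma$\;$\ref{lemmaHom}. For (ii), apply the theorem to $X(K,D,r)$, where $D$ represents $\alpha$ and $r$ is the least common multiple in question, which divides $\ind(\alpha)$.
\end{proof}

\subsection{Cutting the $p$-adic open disc}\label{secDisc}

In this subsection $R=\Z_p[\![t]\!]$ and $K=\Frac(R)$. The completion $K_{(p)}$ has residue field $\F_p(\!(t)\!)$. For an integer $M\ge 1$, put
\[
B=\Z_p[t,y]/(t^M-py)=\Z_p[t,\,t^M/p]\,,\qquad R_2=\Z_p[\![t,w]\!]/(p-t^Mw)\,.
\]
Let $R_1$ be the $p$-adic completion of $B$, and $R_0$ the $t$-adic completion of $R_2[1/w]$. Since $t^M\in pR_1$, the ring $R_1$ is an $R$-algebra. We map it to $R_0$ by $y\mapsto 1/w$. Geometrically, $R_1$ corresponds to the closed disc $|t|^M\le|p|$, and $R_2$ to the annulus $|p|<|t|^M<1$.

\begin{lemma}\label{lemmaDisc}
For every $M\ge 1$, the diagram $R_1\to R_0\leftarrow R_2$ is a patching datum for $(R,t)$.
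\end{lemma}
\begin{proof}
The ring $R_2$ is a complete regular local ring with parameters $t,w$, and $R_2/tR_2=\F_p[\![w]\!]$. So $R_0$ is a complete discrete valuation ring with uniformizer $t$ and residue field $\F_p(\!(w)\!)$. Each element of $R_0$ has a unique expansion
\[
\sum_{j\ge 0}t^j\sum_{i\gg-\infty}c_{ij}w^i\,,\qquad c_{ij}\in\{0,1,\dotsc,p-1\}\,.
\]
The elements of $R_2$ are those whose expansion is supported in $i\ge 0$.

The ring $B$ is free over $\Z_p[y]$ with basis $1,t,\dotsc,t^{M-1}$. So an element of $R_1$ has a unique expansion, with the same digits, in the monomials
\[
p^at^ly^b=t^{Ma+l}w^{a-b}\qquad(a,b\ge 0,\;\;0\le l<M),
\]
with finitely many terms for each $a$. Thus $R_1$ is identified with the set of expansions supported in $i\le j/M$. In the same way, the monomials $p^at^l$ with $a,l\ge 0$ identify $R$ with the set of expansions supported in $0\le i\le j/M$. This proves (P.2).

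The noetherian ring $R_1$ is $(p,t)$-adically complete, hence $t$-adically complete, and (P.1) follows. By Lemma$\;$\ref{lemmaField}, $K_2=\Frac(R_2)$, which gives (P.3).
\end{proof}

The next two lemmas provide points over the two pieces.

\begin{lemma}\label{lemmaAnnulus}
Let $X$ be a $K$-variety with a point over $K_{(p)}$. Then $X(K_2)\neq\emptyset$ if $M$ is large enough.
\end{lemma}
\begin{proof}
By Coro.$\;$\ref{coroEC}, $X$ has a point over the fraction field of the henselization of $R_{(p)}$. By the local structure of \'etale algebras, this point is defined over a field $K(\theta)$, where $\theta$ lies in the maximal ideal of the henselization and its minimal polynomial over $K$ belongs to $R_{(p)}[Z]$ and has $0$ as a simple root modulo $p$. Clearing denominators, we get $\Phi\in R[Z]$, irreducible over $K$, with
\[
\Phi(\theta)=0\,,\qquad\Phi(0)\in pR\,,\qquad\Phi'(0)\notin pR\,.
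\]
Write $\Phi'(0)=t^mc+pc'$ with $c\in R^*$ and $c'\in R$, and take $M>2m$. In $R_2$ we have $p=t^Mw$. So $\Phi'(0)$ is $t^m$ times a unit of $R_2$, and $\Phi(0)\in t\,\Phi'(0)^2R_2$. By Newton's lemma, $\Phi$ has a root in $R_2$. Hence $K(\theta)$ embeds in $K_2$ over $K$.
\end{proof}

\begin{lemma}\label{lemmaDescent}
Fix $M\ge 1$ and let $L/K$ be a finite field extension.

$(\mathrm{i})$ Let $\phi$ be a quadratic form over $L$. There are a finite \'etale $\Q_p(t)$-algebra $C$, a homomorphism $C\to K_1$ and a pair $(L',\phi')$ over $C$, as in $\S\ref{secHom}$, which becomes isomorphic to $(L,\phi)$ over $K_1$.

$(\mathrm{ii})$ The same holds for a central simple $L$-algebra $D$ in place of $\phi$. If $D$ has period $e$, the pair $(L',D')$ can be chosen such that $D'^{\otimes e}$ is a matrix algebra over $L'$.
\end{lemma}
\begin{proof}
By Weierstrass preparation, every nonzero element of $R$ is the product of a unit, a power of $p$ and a monic polynomial. So the given pair extends to a pair over $R[1/s]$, where $s=p\Delta$ for some monic $\Delta\in\Z_p[t]$. In case (ii) we choose $\Delta$ such that the $e$-th tensor power of the extended algebra is a matrix algebra.

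Let $B^h$ be the henselization of $B$ along $pB$. The rings $B^h$ and $R_1$ are noetherian and flat over $B$, and they are henselian along $s$, which is a nonzerodivisor in both. We claim that $B^h/s^jB^h\to R_1/s^jR_1$ is bijective for all $j$.

The $B$-module $B/s^jB$ has a finite filtration with quotients $B/\q$, for primes $\q$ containing $s$. By flatness, it suffices to show that the henselization and the completion of each such $B/\q$ along $p$ agree. This is clear if $p\in\q$. Otherwise $B/\q=\Z_p[\tau,z]$, where $\tau\in\overline{\Q}_p$ is a root of $\Delta$ and $z=\tau^M/p$. If $|z|\le 1$, then $B/\q$ is finite over $\Z_p$, hence already complete. If $|z|>1$, the non-leading coefficients of the minimal polynomial of $1/z$ lie in $p\Z_p$, which shows that $p$ is invertible in $\Z_p[z]$. Then the henselization and the completion are both zero. The claim follows.

So $B^h$ and $R_1$ have the same $s$-adic completion. Applying Thm.$\;$\ref{thmApprox} (ii) to each of them, we find that base change from $B^h[1/s]$ to $R_1[1/s]$ is bijective on isomorphism classes of pairs. Thus our pair over $R_1[1/s]$ comes from a pair $(L',\phi')$, resp. $(L',D')$, over $B^h[1/s]$. In case (ii), let $N$ be the degree of $D$. The pairs $(L',D'^{\otimes e})$ and $(L',\mathrm{M}_{N^e}(L'))$ become isomorphic over $R_1[1/s]$, so they are isomorphic. Hence $D'^{\otimes e}$ is a matrix algebra.

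Finally, $B^h\otimes_{\Z_p[t]}\Q_p(t)$ maps to $K_1$ and is a filtered colimit of finite \'etale $\Q_p(t)$-algebras. Our data are of finite presentation, so they are defined over one of these algebras.
\end{proof}

\section{The $u$-invariant and the period-index bound}\label{sec4}

\subsection{Complete local domains}

\begin{prop}\label{propLocal}
Let $L$ be the fraction field of a $2$-dimensional complete noetherian local domain of characteristic $0$ with finite residue field.

Then every quadratic form of rank $\ge 9$ over $L$ is isotropic, and every $\alpha\in\Br(L)$ satisfies $\ind(\alpha)\,|\,\per(\alpha)^2$.
\end{prop}
\begin{proof}
Let $p$ be the residue characteristic. By Cohen's structure theorem, $L$ is a finite extension of $K=\Frac(\Z_p[\![t]\!])$. We use the notation of $\S$\ref{secDisc}. Let $X$ be one of the following $K$-varieties:

(1) $X(L,\phi)$, where $\phi$ has rank $\ge 9$;

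(2) $X(L,D,r)$, where $D$ has period $e$ and $r=\gcd(e^2,\deg D)$.

\noindent By Lemma$\;$\ref{lemmaHom}, $X$ is rationally homogeneous and we have to show that $X(K)\neq\emptyset$.

The algebra $L\otimes_KK_{(p)}$ is a product of complete discretely valued fields whose residue fields are finite over $\F_p(\!(t)\!)$. They contain $\Q_p$, so they are not formally real. By Prop.$\;$\ref{propDVF}, $X(K_{(p)})\neq\emptyset$. By Lemma$\;$\ref{lemmaAnnulus} we can fix $M$ such that $X(K_2)\neq\emptyset$.

For this $M$, take $C$ and the pair over $C$ given by Lemma$\;$\ref{lemmaDescent}. The algebra $L'$ is a finite product of $p$-adic function fields. By Thm.$\;$\ref{thmKnown}, over each factor the form $\phi'$ is isotropic, resp. the algebra $D'$ has index dividing $r$. So $X(L',\phi')$, resp. $X(L',D',r)$, has a $C$-point. After base change to $K_1$ we get $X(K_1)\neq\emptyset$.

Lemma$\;$\ref{lemmaDisc} and Prop.$\;$\ref{propFact} (ii) now show that $X(K)\neq\emptyset$.
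\end{proof}

\subsection{Arithmetic henselian domains}\label{secMain}

For the rest of the paper, $R$ is an arithmetic henselian domain with ideal $I$ and fraction field $K$. The normalization of $R$ is finite over $R$, so we may and do assume that $R$ is normal. We fix a nonzero element $t\in I$. Then $(R,tR)$ is henselian.

\begin{lemma}\label{lemmaRes}
Let $\p$ be a prime of $R$ containing $t$. If $\p$ has height $2$, its residue field is finite. If $\p$ has height $1$, its residue field is of local or global type.
\end{lemma}
\begin{proof}
Every maximal ideal of $R$ contains $I$, and therefore has finite residue field. This proves the first assertion.

The scheme $\Spec(R/tR)$ is connected and contains a prime of height 2, so it has no isolated point. Hence $\dim R/\p=1$ when $\p$ has height 1. If $I\subseteq\p$, then $R/\p$ is finitely generated over $\Z$ and its fraction field is a global field. Otherwise $R/(\p+I)$ is artinian. It is also local, since the domain $R/\p$ is henselian along the image of $I$. Thus $R/\p$ is an excellent henselian local domain with finite residue field. Its normalization is an excellent henselian discrete valuation ring with finite residue field.
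\end{proof}

\begin{proof}[Proof of Thm.$\;\ref{thmU}$]
Let $\phi$ be a torsion form of rank $\ge 9$ over $K$. By Lemma$\;$\ref{lemmaRes} and Propositions \ref{propDVF} and \ref{propLocal}, $\phi$ is isotropic over $K_{\p}$ for every $\p$ containing $t$. By Coro.$\;$\ref{coroLG} (i) it is isotropic over $K$. So $u(K)\le 8$.

For the opposite inequality, compose the valuation of a minimal prime of $tR$ with a discrete valuation of its residue field, chosen by Lemma$\;$\ref{lemmaRes} to have a finite residue field $k$. We get a valuation $v$ of $K$ with value group $\Z^2$ and residue field $k$. The map $x\mapsto x^2+x$ on $k$ is not injective, so it misses some element. That element is a sum of two squares in $k$, and we lift it to a sum of two squares $c$ in the valuation ring.

The form $\nu=X^2+XY-cY^2$ has discriminant $1+4c$, which is a sum of squares, so $\nu$ is torsion. Its reduction has no nontrivial zero, so its values at nonzero vectors have valuations in $2\Z^2$. If $v(\pi_1)$ and $v(\pi_2)$ form a basis of $\Z^2$, it follows that $\langle 1,\pi_1,\pi_2,\pi_1\pi_2\rangle\otimes\nu$ is an anisotropic torsion form of rank 8.
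\end{proof}

\begin{proof}[Proof of Thm.$\;\ref{thmPI}$]
By Lemma$\;$\ref{lemmaRes} and Propositions \ref{propDVF} and \ref{propLocal}, the index of $\alpha$ over $K_{\p}$ divides $\per(\alpha)^2$ for every $\p$ containing $t$. We conclude by Coro.$\;$\ref{coroLG} (ii).
\end{proof}

\begin{example}\label{examSharp}
Let $R=\Z[\![t]\!]$ and $n\ge 2$. Take a character $\chi$ of $\mathrm{Gal}(\overline{\Q}/\Q)$ of order $n$, and two primes which split completely in the cyclic field $F$ cut out by $\chi$. Let $\beta\in\Br(\Q)$ have invariants $1/n$ and $-1/n$ at these two primes and $0$ elsewhere. Then $\beta_F$ has index $n$. The class $\alpha=\beta+(\chi,t)\in\Br(K)$ has period $n$. By the index formula of Nakayama and Witt, its index over $\Q(\!(t)\!)$ is $[F:\Q]\cdot\ind(\beta_F)=n^2$. So Thm.$\;$\ref{thmPI} is optimal for every period.
\end{example}

\subsection{Sums of squares}

\begin{thm}\label{thmP}
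Let $K$ be the fraction field of an arithmetic henselian domain.

Then every sum of squares in $K$ is a sum of five squares.
\end{thm}
\begin{proof}
Let $a\neq 0$ be a sum of squares and put $\phi=\langle 1,1,1,1,1,-a\rangle$. Let $\p$ be a prime containing $t$. If $\p$ has height 2, then $K_{\p}$ contains some $\Q_p$, over which $\langle 1,1,1,1,1\rangle$ is isotropic. If $\p$ has height 1, then $\phi$ is isotropic over $K_{\p}$ by Prop.$\;$\ref{propDVF} (iii). By Coro.$\;$\ref{coroLG} (i), $\phi$ is isotropic over $K$. Hence $\langle 1,1,1,1,1\rangle$ represents $a$.
\end{proof}

\begin{remark}
Four squares do not suffice for $R=\Z[\![t]\!]$. The polynomial $t^2+28$ has the simple root $\tau=2\sqrt{-7}\in 2\Z_2$. The prime $(t-\tau)$ of $\Z_2[\![t]\!]$ has residue field $\Q_2$, over which $\langle 1,1,1,1\rangle$ is anisotropic. So a nonzero sum of four squares has even valuation at this prime, whereas $t^2+28$ has valuation 1.
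\end{remark}

Our arguments need a rational group acting transitively on points. The splitting fields of a division algebra are not all conjugate, and for this reason we leave the following question open.

\begin{question}
Is every central division algebra of prime degree over $\Frac(\Z[\![t]\!])$ cyclic?
\end{question}

\begin{thebibliography}{HHK15}

\bibitem[Be25]{Be25} O. Benoist, \emph{The Pythagoras number of fields of transcendence degree $1$ over $\Q$}, preprint, 2025.

\bibitem[BC22]{BC22} A. Bouthier and K. \v{C}esnavi\v{c}ius, \emph{Torsors on loop groups and the Hitchin fibration}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem[CDLR]{CDLR} M. D. Choi, Z. D. Dai, T. Y. Lam and B. Reznick, \emph{The Pythagoras number of some affine algebras and local algebras}, J. reine angew. Math. \textbf{336} (1982).

\bibitem[CTOP]{CTOP} J.-L. Colliot-Th\'el\`ene, M. Ojanguren and R. Parimala, \emph{Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes}, in: Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund. Res., 2002.

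\bibitem[GR03]{GR03} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. \textbf{1800}, Springer, 2003.

\bibitem[Ha88]{Ha88} D. Harbater, \emph{Galois covers of an arithmetic surface}, Amer. J. Math. \textbf{110} (1988).

\bibitem[HHK09]{HHK09} D. Harbater, J. Hartmann and D. Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. \textbf{178} (2009).

\bibitem[HHK15]{HHK15} D. Harbater, J. Hartmann and D. Krashen, \emph{Refinements to patching and applications to field invariants}, Int. Math. Res. Not. (2015).

\bibitem[HB10]{HB10} D. R. Heath-Brown, \emph{Zeros of systems of $p$-adic quadratic forms}, Compos. Math. \textbf{146} (2010).

\bibitem[Hu13]{Hu13} Y. Hu, \emph{Division algebras and quadratic forms over fraction fields of two-dimensional henselian domains}, Algebra Number Theory \textbf{7} (2013).

\bibitem[Le13]{Le13} D. B. Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. reine angew. Math. \textbf{679} (2013).

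\bibitem[LPS14]{LPS14} M. Lieblich, R. Parimala and V. Suresh, \emph{Colliot-Th\'el\`ene's conjecture and finiteness of $u$-invariants}, Math. Ann. \textbf{360} (2014).

\bibitem[Me19]{Me19} V. Mehmeti, \emph{Patching over Berkovich curves and quadratic forms}, Compos. Math. \textbf{155} (2019).

\bibitem[PS10]{PS10} R. Parimala and V. Suresh, \emph{The $u$-invariant of the function fields of $p$-adic curves}, Ann. of Math. \textbf{172} (2010).

\bibitem[PS14]{PS14} R. Parimala and V. Suresh, \emph{Period-index and $u$-invariant questions for function fields over complete discretely valued fields}, Invent. Math. \textbf{197} (2014).

\bibitem[Sa97]{Salt97} D. J. Saltman, \emph{Division algebras over $p$-adic curves}, J. Ramanujan Math. Soc. \textbf{12} (1997); correction, ibid. \textbf{13} (1998).

\bibitem[Sp55]{Sp55} T. A. Springer, \emph{Quadratic forms over fields with a discrete valuation I}, Indag. Math. \textbf{17} (1955).

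\bibitem[SP]{SP} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Su20]{Su20} V. Suresh, \emph{Third Galois cohomology group of function fields of curves over number fields}, Algebra Number Theory \textbf{14} (2020).

\end{thebibliography}

\end{document}
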